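\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{theorem-1}{Theorem \ref{thm:1} (Horn filling)}
\newtheorem*{theorem-2}{Theorem \ref{thm:2} (Recognition)}
\newtheorem*{theorem-3}{Theorem \ref{thm:3} (Integration)}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\OO{{\mathcal O}}
\def\T{{\mathcal T}}
\def\W{{\mathcal W}}
\def\KK{{\mathsf K}}
\def\id{{\rm id}}
\def\ev{{\rm ev}}
\def\pr{{\rm pr}}

\begin{document}

\title{\bf Integration of higher Lie algebroids\\ over complex spaces}
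\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Lie's third theorem for higher Lie algebroids in analytic geometry, over bases that may be singular and non-reduced. First, we show that the Maurer--Cartan simplices of such an algebroid form a Kan simplicial Banach analytic space. We then locate the infinitesimal simplices inside it, and cut out a finite-dimensional model that contains them. It follows that every higher Lie algebroid over a Stein space of bounded embedding dimension is isomorphic to the differentiation, in the sense of Cabrera and del Hoyo, of a higher Lie groupoid made of Stein spaces. Over an arbitrary complex space the same holds after passing to a Stein cover, and the groupoid presents a canonical stack. Finally, we integrate finitely generated Lie--Rinehart algebras, cotangent complexes of singular affine Poisson varieties, and real-analytic higher Lie algebroids.
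\end{abstract}

\tableofcontents

\section{Introduction}

Higher Lie theory relates simplicial spaces satisfying horn-filling conditions to semi-free differential graded algebras. The former are the higher Lie groupoids, and the latter are the Chevalley--Eilenberg algebras of higher Lie algebroids. Complex geometry supplies many algebroids of this kind. Singular foliations, vector fields on a singular variety and one-forms on a Poisson variety form coherent sheaves with a bracket. These sheaves are rarely locally free, and their resolutions are higher Lie algebroids \cite{LL,HHS}, often of infinite length and often over a singular base.

The passage from groupoids to algebroids is now understood. After work of \v Severa and others \cite{Severa,LRWZ}, Cabrera and del Hoyo \cite{CdH} described it as an explicit quotient of the algebra of normalized cochains. Among the problems they list is the converse one, of finding finite-dimensional integrations. For ordinary Lie algebroids this is the subject of \cite{CF,TZ}, and of \cite{LSX} over complex manifolds. Over a point it was solved by Rogers and Wolfson \cite{RW}, following \cite{Getzler,Henriques}. Over a smooth manifold, \v Severa and \v Sira\v n \cite{SS} constructed an infinite-dimensional global integration, and finite-dimensional local ones over coordinate charts.

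In this paper we solve the integration problem over complex spaces. We allow singularities and nilpotents in the base, and we put no bound on the length of the algebroid. There are no partitions of unity here, the tangent sheaf of the base is not a vector bundle, and morphisms are not determined by their values at points. We therefore work throughout with relative tangent bundles and with extension theorems from non-reduced subspaces.

\medskip

{\bf Main contributions.}
Let $A$ be a higher Lie algebroid over a complex space $X$. As in \cite{Sullivan,Henriques,SS}, we start from the space $S_n$ of solutions of the Maurer--Cartan equation of $A$ on the real simplex $\Delta^n$. We adapt the Kuranishi map of \cite{SS} so that it also controls the equations of $X$.

\begin{theorem-1}
The $S_n$ form a simplicial Banach analytic space with $S_0=X$, whose horn maps are smooth and surjective.
\end{theorem-1}

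Second, we need a way to prescribe the differentiation of a groupoid up to isomorphism, and not only up to quasi-isomorphism. Denormalizing the Chevalley--Eilenberg algebra gives a simplicial nilpotent thickening $I$ of the base, the \emph{infinitesimal nerve}. It comes with an explicit map $I\to S$.

\begin{theorem-2}
If a higher Lie groupoid $G$ has the same objects as $I$, contains $I$ as a closed simplicial subspace, and has the dimensions dictated by the ranks of $A$, then its differentiation is isomorphic to $A$.
\end{theorem-2}

The third and main step is to factor $I\to S$ through such a $G$. We build $G_n$ as a neighborhood of the union of $I_n$ and the degenerate simplices, together with further small components. This neighborhood has to be transverse to the homotopies along the whole degeneracy locus. We achieve this by carrying through the induction a linear datum, which we call a \emph{transport}. In the statement, and throughout, the components of a Stein space are assumed to have bounded embedding dimension. This holds for Stein manifolds and affine schemes of finite type.

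\begin{theorem-3}
Let $A$ be a higher Lie algebroid over a complex space $X$, and let $U$ be the disjoint union of a cover of $X$ by Stein open sets. There is a higher Lie groupoid $G$ with $G_0=U$, with every $G_n$ a Stein space, whose differentiation is isomorphic to $A|_U$. It admits a stalkwise weak equivalence $G\to S$. In particular, every higher Lie algebroid over a Stein space is integrable.
\end{theorem-3}

Thus the stack defined by $S$, which depends functorially on $A$, always has a finite-dimensional presentation. As applications we integrate finitely generated Lie--Rinehart algebras and singular affine Poisson varieties (Corollaries \ref{cor:LR} and \ref{cor:poisson}), and we obtain Lie's third theorem for real-analytic higher Lie algebroids (Corollary \ref{cor:real}).

\medskip

{\bf Outlook and future directions.}
The following questions are not settled here.

\noindent\emph{- Non-Stein bases}: For general $X$ our groupoid lives over a Stein cover. We do not claim that one can take $G_0=X$. Nor is $G$ functorial, although the stack it presents is.

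\noindent\emph{- Cohomology}: Over a Stein base, all infinitesimal cocycles integrate to $G$ (Proposition \ref{prop:cocycles}). We do not prove that the van Est map is injective in cohomology.

\noindent\emph{- Shifted symplectic forms}: The groupoid of a singular Poisson variety should be 1-shifted symplectic, with non-degeneracy expressed through cotangent complexes.

\smallskip

{\bf Recent related work.}
Dorsch \cite{Dorsch} identifies the quotient of \cite{CdH} with \v Severa's differentiation. Brantner, Magidson and Nuiten \cite{BMN} integrate very general algebroids to formal stacks. To\"en and Vezzosi \cite{TV} construct analytic leaf spaces for certain quasi-smooth derived foliations, whose tangent complexes extend in the direction opposite to ours. Laurent-Gengoux and Louis \cite{LL2} approach the finite-dimensional integration of smooth singular foliations through bi-submersions. The idea of extracting a finite-dimensional model from a space of paths or simplices is that of \cite{TZ,RW}.

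\smallskip

{\bf Organization.}
Section 2 constructs $S$ and proves Theorem \ref{thm:1}. Section 3 studies the infinitesimal nerve and proves Theorem \ref{thm:2}. Section 4 contains the inductive proof of Theorem \ref{thm:3}, and Section 5 gives refinements and applications.

\section{The space of simplices}

In this section we fix the analytic setting, construct the Banach analytic space of Maurer--Cartan simplices, and show that it satisfies the horn-filling conditions.

\subsection{Groupoids and algebroids over complex spaces}

Complex spaces are Hausdorff and paracompact. They need not be reduced, and they may have any number of components. A {\bf Stein space} is a disjoint union of connected Stein spaces, each of bounded embedding dimension. Such a component embeds in some $\C^N$ \cite{Wiegmann}, and a vector bundle on it is generated by finitely many sections. Unions and intersections of closed subspaces are defined by intersections and sums of ideals.

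We also use Douady's Banach analytic spaces \cite{Douady}, which are locally the zero loci, possibly non-reduced, of holomorphic maps between open sets of Banach spaces. A morphism $P\to H$ is {\bf smooth} if it is locally a projection $H\times\E\to H$ with $\E$ a Banach space, and {\bf \'etale} if it is a local isomorphism. A smooth morphism has a vertical tangent bundle $V(P/H)$. Linear maps and splittings are always bounded.

\begin{remark}[Standard facts]\label{rmk:facts}
Smooth morphisms are stable under composition and base change. We will also use the following.
\begin{enumerate}[a)]
\item A morphism between smooth spaces over $H$ is smooth where its vertical derivative is split surjective, and \'etale where it is invertible. A fiber product of smooth spaces over $H$ is smooth over $H$ where the sum of the two vertical derivatives is split surjective. This is the implicit function theorem with parameters, applied to ambient representatives.
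\item Two morphisms to a Banach analytic space, defined on closed subspaces of a complex space, glue on the union if they agree on the intersection. Indeed, the completed tensor product with a Banach space is exact on coherent sheaves.
\item A morphism of complex spaces is smooth at a point if it has there the lifting property for surjections of local Artin algebras \cite{Grothendieck}.
\end{enumerate}
\end{remark}

Given a complex space $T$ and $y:T\to P$, write $\T_yP$ for the $\OO_T$-module of first-order deformations of $y$. If $P\to H$ is smooth, then $\T_yP$ surjects onto the deformations of the composite $T\to H$, and the kernel is the sheaf of sections of $y^*V(P/H)$. When $T$ is a point, $\T_yP$ is the Zariski tangent space, and this surjection splits.

\begin{definition}
A {\bf higher Lie groupoid} is a simplicial complex space $G$ whose horn maps $G_n\to G^{\Lambda^n_j}$ are smooth and surjective. It is a {\bf Lie $m$-groupoid} if they are isomorphisms for $n>m$.
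\end{definition}

\begin{definition}
A {\bf higher Lie algebroid} $A$ over $X$ is given by a sheaf of commutative differential graded $\C$-algebras $(\A,d)$, with $\A^0=\OO_X$, which as a graded $\OO_X$-algebra is locally free on $r_k<\infty$ generators of degree $k$, for each $k\geq1$. We write $A_k$ for the vector bundle of rank $r_k$ dual to the indecomposables of degree $k$. It is a {\bf Lie $m$-algebroid} if $r_k=0$ for $k>m$.
\end{definition}

Since $\A^1$ is coherent, $d$ satisfies the chain rule on functions. A {\bf chart} is an open set $B\subset X$, presented by equations $f_1,\dots,f_s$ in a polydisc $B'$ of a vector space $W_0$, together with a choice of generators of $\A|_B$. We write $\xi^a$ for the generators and the coordinates of $W_0$ taken together, and $W_k=\C^{r_k}$. Let $\A'$ be the free graded commutative $\OO(B')$-algebra on the $\xi^a$ of positive degree, and choose lifts $Q^a\in\A'$ of the $d\xi^a$. The derivation $Q=\sum Q^a\partial_a$ of $\A'$ then satisfies
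\begin{equation}\label{eq:ideal}
Qf_j\in(f_1,\dots,f_s),\qquad QQ^a\in(f_1,\dots,f_s).
\end{equation}

\subsection{Flat forms and the Maurer--Cartan equation}

We work with Whitney's flat forms, because they form Banach spaces and can be pulled back along piecewise linear (PL) maps. On a simplex, a flat form is a complex-valued $L^\infty$ form whose differential is also $L^\infty$. Such forms have traces on all subpolyhedra. We write $\Omega(K)$ for the flat forms on a compact polyhedron $K$.

\begin{remark}[Flat forms]\label{rmk:flat}
We refer to \cite[Ch.~IX--X]{Whitney} for the basic theory.
\begin{enumerate}[a)]
\item $\Omega(K)$ is a commutative Banach differential graded algebra, contravariant for PL maps, and $\Omega^0(K)$ consists of the Lipschitz functions. Integration over simplices is bounded and satisfies Stokes' theorem.
\item We have $\Omega(K\cup L)=\Omega(K)\times_{\Omega(K\cap L)}\Omega(L)$. Restriction to a subpolyhedron is split surjective: pull back to a regular neighborhood and multiply by a cut-off function.
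\item If $g$ is holomorphic on $B'$, then $u\mapsto g\circ u$ is holomorphic on the open set of Lipschitz maps $K\to B'$, as one sees from the Taylor series and the Cauchy estimates.
\item Let $K$ be a simplex with a vertex at the origin, or the horn at that vertex. The radial operator $(h\alpha)_u=\int_0^1t^{p-1}i_u\alpha_{tu}\,dt$ on $p$-forms is bounded and commutes with restriction to the horn. It satisfies $dh+hd=1-\ev$, where $\ev$ is evaluation at the origin.
\end{enumerate}
\end{remark}

Fix a chart, and put $E(K)=\bigoplus_k\Omega^k(K)\otimes W_k$. Consider the open set of those $\alpha=(\alpha^a)\in E(K)$ whose degree zero part maps $K$ into $B'$. Any $g\in\A'$ gives a form $g(\alpha)$, holomorphic in $\alpha$. Setting $F^a=d\alpha^a-Q^a(\alpha)$, the chain rule gives
\begin{equation}\label{eq:chain}
d(g(\alpha))=(Qg)(\alpha)+\sum_aF^a\,(\partial_ag)(\alpha).
\end{equation}
Let $S_B(K)$ be the Banach analytic space defined by the equations $f_j(\alpha)=0$ and $F^a=0$.

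By Remark \ref{rmk:flat}b), $S_B$ takes unions of polyhedra to fiber products. Locally, a change of chart is a substitution by elements of $\A'$. It preserves the equations by \eqref{eq:chain}, and the induced map does not depend on the lifts, since these differ by multiples of the $f_j$. Given a finite cover of $K$ by subpolyhedra $K_i$, and charts $B_i$, we can therefore form the subspace of $\prod S_{B_i}(K_i)$ of families that agree on the overlaps. Agreement is tested on a subdivision fine enough for the substitutions to be defined. Refinements give open embeddings, so these spaces glue.

\begin{definition}
The resulting Banach analytic space is denoted $S(K)$. The {\bf space of simplices} of $A$ is the simplicial object $S_n=S(\Delta^n)$.
\end{definition}

The space $S(K)$ is functorial in $A$ and in PL maps, and takes unions to fiber products. A point $y\in S(K)$ has an underlying map $y:K\to X$, and pulls back sections $c$ of $\A$ to flat forms $y^*c$. We refer to tangent vectors to $S(K)$ as \emph{vectors on $K$}.

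\subsection{Filling horns}

We now linearize the equations. The map $\kappa$ below is the Kuranishi map of \cite[\S4]{SS}.

\begin{lemma}\label{lem:kuranishi}
Let $K$ be a simplex or a horn, as in Remark \ref{rmk:flat}d), and let $Z(K)\subset E(K)$ be the space of closed elements with zero component in degree $0$. Then $\kappa(\alpha)^a=\alpha^a-hQ^a(\alpha)$ is a local biholomorphism, and $S_B(K)=\kappa^{-1}(B\times Z(K))$ as Banach analytic spaces.
\end{lemma}

\begin{proof}
We first claim that $1-hM$ is invertible whenever $M$ is multiplication by a finite matrix of flat forms. Put $|v|_\mu=\operatorname{ess\,sup}e^{-\mu|u|}|v_u|$. The formula for $h$ gives $|hv|_\mu\leq C\mu^{-1}|v|_\mu$. Using $dh=1-\ev-hd$, we get
$$|hMv|_\mu\leq C\mu^{-1}|v|_\mu,\qquad |dhMv|_\mu\leq C|v|_\mu+C\mu^{-1}(|v|_\mu+|dv|_\mu),$$
with $C$ independent of $\mu$. So $hM$ is a contraction for the equivalent norm $|v|_\mu+\epsilon|dv|_\mu$, when $\epsilon$ is small and $\mu$ is large. This proves the claim. The derivative of $\kappa$ has the form $1-hM$, so $\kappa$ is a local biholomorphism.

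Let $\Psi=(f_j(\alpha),F^a)$, which has finitely many non-zero components. Applying \eqref{eq:chain} to the $f_j$ and the $Q^a$, and using \eqref{eq:ideal}, we find $d\Psi=M(\alpha)\Psi$ for a matrix depending holomorphically on $\alpha$. Also $dhF=d\kappa$, since $dhd\alpha=d\alpha$, and $\ev\,\kappa=\ev\,\alpha$. Hence
$$(1-hM(\alpha))\Psi=\ev\,\Psi+dh\Psi=\big(f_j(\ev\,\kappa),\,d\kappa\big).$$
The operator on the left is invertible. The equation $\Psi=0$ defines $S_B(K)$, and the right-hand side defines $\kappa^{-1}(B\times Z(K))$, so the two subspaces coincide.
\end{proof}

Call $(L,K)$ a {\bf standard pair} if $L$ is a PL ball and $K\subset\partial L$ is a PL ball of codimension one in $L$. Any such pair is PL homeomorphic to a simplex and one of its horns \cite{RS}.

\begin{theorem}[Horn filling]\label{thm:1}
For every standard pair, $S(L)\to S(K)$ is smooth and surjective. In particular, $S$ is a simplicial Banach analytic space with $S_0=X$, whose horn maps are smooth and surjective.
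\end{theorem}

\begin{proof}
We can assume that $(L,K)=(\Delta,\Lambda)$. A PL retraction $\Delta\to\Lambda$ gives a section, hence surjectivity. It also splits $Z(\Delta)\to Z(\Lambda)$. As $\kappa$ commutes with restriction, Lemma \ref{lem:kuranishi} shows that $S_B(\Delta)\to S_B(\Lambda)$ is smooth for every chart.

Given $y\in S(\Delta)$, take an iterated barycentric subdivision in which $y$ maps each simplex into a chart. Such subdivisions preserve simplicial collapses \cite{Whitehead}. So there is a filtration $\Lambda=L_0\subset\dots\subset L_p=\Delta$, in which $L_t$ is obtained from $L_{t-1}$ by attaching a small simplex $\Delta_t$ along a horn $\Lambda_t$. Near $y$, each $S(L_t)\to S(L_{t-1})$ is a base change of some $S_B(\Delta_t)\to S_B(\Lambda_t)$.
\end{proof}

We write $V(L,K)$ for the vertical bundle of $S(L)\to S(K)$. Its elements are the vectors on $L$ that vanish on $K$. Later we will need functions that separate these vectors over large open sets.

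\begin{definition}
A {\bf tame set} is an open set $\W=\{y\in S_n: y(K_i)\subset X_i\}$, given by finitely many subpolyhedra $K_i$ whose interiors cover $\Delta^n$ and by Stein open sets $X_i\subset X$. For a degeneracy map $u:\Delta^{n'}\to\Delta^n$, the data $(u^{-1}K_i,X_i)$ define a tame set $u^*\W\subset S_{n'}$.
\end{definition}

Every point of $S_n$ lies in a tame set. If $X$ is Stein, then $S_n$ is itself tame.

\begin{lemma}\label{lem:tame}
On each connected component of a tame set there is a holomorphic map $\Phi$ to a Banach space whose derivative is split injective on every fiber of $V(\Delta^n,\Lambda^n_0)$.
\end{lemma}

\begin{proof}
Only finitely many components of each $X_i$ are involved. On these, choose finitely many sections $c$ of $\A$ which contain, near each point, the coordinates of a chart in degrees $\leq n$. Let $\Phi(y)$ be the collection of the forms $(y|_{K_i})^*c$.

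Given $y$, take a filtration as in the previous proof, so fine that each $\Delta_t$ lies in some $K_i$ and is mapped into one of these charts. The spaces $V_y(\Delta,L_t)$ form a split filtration of $V_y(\Delta,\Lambda)$, with quotients $V_y(\Delta_t,\Lambda_t)$. The derivative of $\kappa$ carries such a quotient onto $\ker(Z(\Delta_t)\to Z(\Lambda_t))$, which is complemented in $E(\Delta_t)$. So there is a projection $E(\Delta_t)\to V_y(\Delta_t,\Lambda_t)$. Composing $D\Phi$ with the restrictions to the $\Delta_t$ and with these projections, we get a map $V_y(\Delta,\Lambda)\to\bigoplus_tV_y(\Delta_t,\Lambda_t)$. It is triangular with identities on the diagonal, hence invertible.
\end{proof}

\section{Infinitesimal simplices}

In this section we recall the differentiation functor, show how to recognize its value, and map the infinitesimal nerve to $S$. From now on $U$ is the disjoint union of a cover of $X$ by Stein open sets, and we also write $\A$ and $A_k$ for their restrictions to $U$.

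\subsection{The infinitesimal nerve and differentiation}

Let $\B$ be a non-negatively graded commutative differential algebra. Its {\bf denormalization} can be written as the algebra of degree zero cocycles
$$\KK^n(\B)=Z^0\big(\B\otimes\Lambda[\theta_0,\dots,\theta_n]\big),\qquad |\theta_i|=-1,\quad d\theta_i=1,$$
where an order map $u$ acts by $\theta_i\mapsto\theta_{u(i)}$. Setting $\theta_0=0$ gives an isomorphism of algebras
$$\KK^n(\B)\cong\bigoplus_{k=0}^n\B^k\otimes\Lambda^k[\theta_1,\dots,\theta_n].$$
In the basis $\theta_j-\theta_{j-1}$ this is, up to signs, the description in \cite[\S5.1]{CdH} and \cite{CC}. We call $k$ the {\bf weight}. The positive cofaces preserve it, and their images span the weights less than $n$. The normalized elements are those of weight $n$.

For a cosimplicial algebra $C$, let $N'(C)$ be the quotient of its normalization $C_N$ by the differential ideal generated by the spaces $C_N^n\cap(\ker s^j)^2$. The abstract differentiation theorem of \cite[\S5.2]{CdH} states that $N'$ is left adjoint to $\KK$ and preserves commutativity. The unit $C\to\KK N'(C)$ is surjective, since its normalization is the quotient map.

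\begin{definition}
The {\bf differentiation} of a simplicial complex space $G$ is the sheaf $N'(C)$ on $G_0$, where $C^n$ is the sheaf of germs of functions on $G_n$ at points of $G_0$. We say that $G$ {\bf integrates} $A|_U$ if $G_0=U$ and this sheaf is isomorphic to $\A$, by the identity in degree zero.
\end{definition}

The sheaf $\KK^n(\A)$ is a coherent $\OO_U$-algebra whose positive weight part is nilpotent. It defines a complex space $I_n\supset U$ with the same points as $U$. We call the simplicial space $I$ the {\bf infinitesimal nerve}.

\begin{theorem}[Recognition]\label{thm:2}
Let $G$ be a simplicial complex space with $G_0=U$, such that each $G_n\to G^{\Lambda^n_0}$ is smooth of relative dimension $r_n$ along $U$. If there is a simplicial closed embedding $I\to G$ extending $\id_U$, then $G$ integrates $A|_U$.
\end{theorem}

\begin{proof}
Put $\B=N'(C)$. By adjunction, the surjection $C\to\KK(\A)$ gives a surjection $\B\to\A$, which is the identity in degree zero. We check on stalks that it is injective.

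Let $\bar\B^n$ be the module of indecomposables of degree $n$. The quotient of $\KK^n(\B)$ by the ideal generated by the weights $1,\dots,n-1$ is the square-zero extension $\OO_U\oplus\bar\B^n$. The ideal of $U$ in $G^{\Lambda^n_0}$ is generated by the pullbacks, along the positive faces, of the ideal of $U$ in $G_{n-1}$. These pullbacks are sent to weights $1,\dots,n-1$. So the surjection $C^n\to\OO_U\oplus\bar\B^n$ factors through the local ring of $G_n\times_{G^{\Lambda^n_0}}U$, which is $\OO_U\{z_1,\dots,z_{r_n}\}$ with $U=\{z=0\}$. Hence $\bar\B^n$ is generated by $r_n$ elements.

As $\bar\B^n$ surjects onto the free module $A_n^*$ of rank $r_n$, the two are isomorphic. Lifting free generators of $\A$ now gives a section $\A\to\B$ of graded algebras. It is surjective on indecomposables, hence surjective, and the result follows.
\end{proof}

\subsection{The canonical map to the space of simplices}

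We turn an infinitesimal simplex into a Maurer--Cartan simplex by affine interpolation. Let $t_i$ be the barycentric coordinates on $\Delta^n$, and $d_\Delta$ the de Rham differential. In the graded tensor product $\A\otimes\Lambda[\theta_0,\dots,\theta_n]\otimes\Omega(\Delta^n)$, put
\begin{equation}\label{eq:iota}
\theta=\sum_it_i\theta_i,\qquad\omega=-d_\Delta\theta,\qquad\iota^*(c)=\omega^k(c-\theta\,dc)\quad\text{for }c\in\A^k.
\end{equation}
Since $d\theta=1$ and $d\omega=0$, the element $\iota^*(c)$ lies in $\KK^n(\A)\otimes\Omega^k(\Delta^n)$. Since $\theta^2=0$, the map $\iota^*$ is multiplicative and commutes with holomorphic functions in degree zero. Moreover $d_\Delta\iota^*(c)=\omega^{k+1}dc=\iota^*(dc)$. The element $\theta$ is natural for order maps, so we obtain a simplicial morphism
$$\iota:I\to S.$$
With $\theta_0=0$ we have $\omega^n=\pm n!\,dt_1\cdots dt_n\,\theta_1\cdots\theta_n$, and therefore
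\begin{equation}\label{eq:integral}
\int_{\Delta^n}\iota^*(c)=\pm\,c\,\theta_1\cdots\theta_n\qquad\text{for }c\in\A^n.
\end{equation}

A first-order deformation of $U\to I_n$ that is killed by the positive faces is a derivation $\KK^n(\A)\to\OO_U$ vanishing in weights less than $n$. This is the same as a section of $A_n$. Under this identification, $d_0$ defines a differential $\partial:A_n\to A_{n-1}$. Here $A_0$ stands for first-order deformations of maps to $U$, so that at a point it is the Zariski tangent space. The derivative of $\iota$ gives maps
$$\iota_n:A_n\to V(\Delta^n,\Lambda^n_0)|_U,\qquad d_0\iota_n=\iota_{n-1}\partial,\qquad\iota_0=\id.$$

\begin{lemma}\label{lem:poincare}
Work at the constant simplices at a point $x\in U$, and let $n\geq1$. If $v\in V_x(\Delta^n,\Lambda^n_0)$ and $d_0v=\iota_{n-1}(a')$, then
$$v=\iota_n(a)+d_0u,\qquad\partial a=a',$$
for some $a\in A_{n,x}$ and $u\in V_x(\Delta^{n+1},\Lambda^{n+1}_0)$ depending linearly on $v$.
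\end{lemma}

\begin{proof}
Linearize the equations at a constant solution. We find that the vectors on $K$ are the degree zero cocycles of $\Omega(K)\otimes A_{\bullet,x}$, where $A_k$ has degree $-k$ and its differential is, up to signs, dual to the linear part of $d$. Let $\int v\in A_{n,x}$ be the integral of the top component of $v$. By \eqref{eq:integral} we have $\int\iota_n=\pm\id$, so there is a unique $a$ such that $v'=v-\iota_n(a)$ has integral zero. By Stokes' theorem, $d_0v'=\iota_{n-1}(a'-\partial a)$ also has integral zero. Hence $\partial a=a'$, and $v'$ vanishes on $\partial\Delta^n$.

The kernel of $\int:\Omega(\Delta^n,\partial\Delta^n)\to\C$ has a bounded contraction. This follows by induction from the degreewise split sequence
$$0\to\Omega(\Delta^n,\partial\Delta^n)\to\Omega(\Delta^n,\Lambda^n_0)\to\Omega(\Delta^{n-1},\partial\Delta^{n-1})\to0,$$
whose middle term is contracted by $h$. So $v'$ is the total differential of an element $\eta$ vanishing on $\partial\Delta^n$. Extend $\eta$ from the zeroth face to $\Delta^{n+1}$, by zero on $\Lambda^{n+1}_0$, and let $u$ be the total differential of the extension.
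\end{proof}

\section{The integration theorem}

In this section we construct the factorization $I\to G\to S$, one degree at a time. We begin with the extension results that replace partitions of unity.

\subsection{Extension over Stein spaces}

We use Cartan's Theorem B with Banach coefficients, due to Bungart and Leiterer \cite{Bungart,Leiterer}, in the following form.

\begin{remark}[Theorem B]\label{rmk:B}
Let $T$ be a Stein space, $T_0$ a closed subspace, and $V$ a holomorphic Banach bundle on $T$. Then $H^1(T,V)=0$, and every section of $V|_{T_0}$ extends to $T$. Nilpotents are allowed: after embedding a component of $T$ in $\C^N$, the sheaves involved are locally completed tensor products of coherent sheaves with a Banach space, hence Banach coherent in the sense of \cite{Leiterer}.

Consequently, if the solutions of a locally solvable linear problem form a torsor under a Banach bundle, then any solution over $T_0$ extends to $T$. This applies to lifting a map from a vector bundle through a fiberwise split surjection of Banach bundles. It also applies to lifting through $\T_yS(L)\to\T_yS(K)$, for a standard pair.
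\end{remark}

\begin{lemma}\label{lem:extension}
Let $P\to H$ be smooth, $T\to H$ a morphism from a Stein space, $T_0\subset T$ a closed subspace, and $\sigma:T_0\to P$ a morphism over $H$. Suppose that near the image of each component of $T_0$ there is a holomorphic map $\Phi$ to a Banach space $\E$, with split injective vertical derivative. Then $\sigma$ extends, over $H$, to a neighborhood of $T_0$.
\end{lemma}

\begin{proof}
The components of $T_0$ have disjoint neighborhoods, so we can assume that $T_0$ is connected. By base change we can assume that $H=T$. By Theorem B, the map $D\Phi:\sigma^*V(P/T)\to\E$ has a holomorphic left inverse $\ell$ over $T_0$. Extend the functions $b=\Phi\sigma$ and $\pi=D\Phi\circ\ell$ to $T$. Near $T_0$, replace $\pi$ by
$$\frac1{2\pi i}\int_{|\zeta-1|=1/2}(\zeta-\pi)^{-1}d\zeta,$$
which is idempotent and has the same restriction to $T_0$.

Consider the morphism $z\mapsto\pi(t)(\Phi(z)-b(t))$, where $t$ is the image of $z$ in $T$. It takes values in the Banach bundle $\operatorname{im}\pi$, and its vertical derivative is invertible along $\sigma$. Its zero locus is therefore \'etale over $T$ near the image of $\sigma$, and $\sigma$ factors through it. Finally, a section of an \'etale map over a closed subset of a paracompact space extends to a neighborhood.
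\end{proof}

\subsection{Transports and transversality}

Here we set up the induction. Suppose given an $(n-1)$-truncated simplicial complex space $G$, with $G_0=U$, and a map $\phi:G\to S$. Put
$$H_n=G^{\Lambda^n_0},\qquad P_n=S_n\times_{S(\partial\Delta^n)}G^{\partial\Delta^n}.$$
Thus $P_n$ is the space of simplices whose boundary is lifted to $G$. An extension of $G$ and $\phi$ to degree $n$ gives a map $\sigma_n:G_n\to P_n$. We write $e$ for the last vertex of a simplex, regarded as a map to $U$.

Let $V_z$ be the space of tangent vectors to $P_n$ at $z$ that map to zero in $H_n$. It consists of the pairs $(v,w)$, where $v\in V(\Delta^n,\Lambda^n_0)$, $w$ is a tangent vector to $G_{n-1}$ killed by all the faces, and $d_0v=\phi_*w$.

To compare $V_z$ with $A_n$, we contract a simplex to its last vertex. Let $\Pi^0$ be a point, and for $n\geq1$ let $\Pi^n$ be the cone over $\Delta^{n-1}\times[0,1]$. The cones over the two ends are copies of $\Delta^n$, with the apex as last vertex. We call them the {\bf top} and the {\bf bottom}, and write $\pr:\Pi^n\to\Delta^n$ for the projection. The rest of the boundary of $\Pi^n$ consists of the {\bf sides}
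$$\Sigma^n=\pr^{-1}(\Lambda^n_0),\qquad\Pi^{n-1}=\pr^{-1}(d_0\Delta^n).$$
For $n\geq2$ these meet in $\Sigma^{n-1}\cup\Pi^{n-2}$, and for $n=1$ they are disjoint. Let $K^n$ be the union of the sides and the bottom, so that $(\Pi^n,K^n)$ is a standard pair.

Using the standard triangulation of the prism, let $q:\Pi^n\to\Delta^n$ be the simplicial map which is the identity on the top and sends the bottom to the last vertex. It restricts to the corresponding map on $\Pi^{n-1}$. For a simplex $y$, the point $q^*y\in S(\Pi^n)$ is $y$ on the top and constant on the bottom.

The next two definitions are made together, by recursion. In degree zero, $\varepsilon_0$ and $\lambda_0$ are the identity of $A_0$.

\begin{definition}\label{def:transport}
Assume given a stage of height $n-1$. Let $z:T\to P_n$ be a family, with underlying simplex $y$. A {\bf transport} along $z$ is a linear map $\lambda:e^*A_n\to\T_{q^*y}S(\Pi^n)$ such that
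$$\lambda(a)|_{\Sigma^n}=0,\qquad\lambda(a)|_{\Pi^{n-1}}=\lambda_{n-1}(\partial a),\qquad\lambda(a)|_{\rm bottom}=\iota_n(a).$$
Here $\lambda_{n-1}$ is taken at the zeroth face of $z$. We write $\bar\lambda(a)=(\lambda(a)|_{\rm top},\varepsilon_{n-1}\partial a)$, which is a deformation of $z$ that is vertical over $H_n$.
\end{definition}

\begin{definition}\label{def:stage}
A {\bf stage} of height $m$ is an $m$-truncated simplicial Stein space $G$ with $G_0=U$, and a factorization of $\iota$ as a closed embedding $I\to G$ followed by $\phi:G\to S$, with the following properties and data.
\begin{enumerate}[S1)]
\item For $1\leq k\leq m$, the horn maps of $G_k$ are smooth and surjective, and $\sigma_k$ is surjective.
\item For $1\leq k\leq m$, there are an isomorphism $\varepsilon_k:e^*A_k\to V(G_k/H_k)$ and a transport $\lambda_k$ along $\sigma_k$, with $(\sigma_k)_*\varepsilon_k=\bar\lambda_k$. Over $U$, the map $\varepsilon_k$ is induced by $I_k\to G_k$, and $\lambda_k=\pr^*\iota_k$.
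\item There are a locally constant map from $G$ to a truncated simplicial set $\Gamma$ of \emph{labels}, and a tame set $\W_\gamma$ for each non-degenerate label. For each degeneracy map $u$, including the identity, $\phi$ sends the points labeled $u^*\gamma$ into $u^*\W_\gamma$.
\end{enumerate}
\end{definition}

The space $U$, labeled by the members of the cover, is a stage of height zero. Condition S3) can be ignored when $X$ is Stein. Condition S2) says that $\phi_*\varepsilon_k$ is the top of $\lambda_k$, and that $d_0\varepsilon_k=\varepsilon_{k-1}\partial$.

\begin{remark}\label{rmk:transport}
The three conditions of Definition \ref{def:transport} agree on overlaps, because $\partial^2=0$ and $d_0\iota_n=\iota_{n-1}\partial$. They define a map to vectors on $K^n$, and a transport is a lift of this map to $\Pi^n$. By Remark \ref{rmk:B}, transports exist when $T$ is Stein, and can be prescribed over a closed subspace.
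\end{remark}

The following lemma is the reason for introducing transports.

\begin{lemma}[Transversality]\label{lem:transverse}
Assume given a stage of height $n-1$, and let $\lambda$ be a transport at a point $z\in P_n$ with underlying simplex $y$. Let $(L,K)$ be a standard pair in which the closure of $\partial L\setminus K$ is identified with $\Delta^n$, and let $\tilde y\in S(L)$ extend $y$. Then the following map is split surjective:
$$A_{n,e(z)}\oplus V_{\tilde y}(L,K)\to V_z,\qquad(a,u)\mapsto\bar\lambda(a)+(u|_{\Delta^n},0).$$
\end{lemma}

\begin{proof}
Let $(v,w)\in V_z$. By S2) we have $w=\varepsilon_{n-1}a'$, with $\partial a'=0$ if $n\geq2$. So the vectors $v$ on the top, $0$ on $\Sigma^n$ and $\lambda_{n-1}(a')$ on $\Pi^{n-1}$ agree on overlaps. By Theorem \ref{thm:1} they extend to a vector $\mu$ on $\Pi^n$. By Lemma \ref{lem:poincare}, the restriction of $\mu$ to the bottom is $\iota_n(a)+d_0u_0$, with $\partial a=a'$. Thus $\mu-\lambda(a)$ vanishes on the sides and equals $d_0u_0$ on the bottom.

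Let $L'$ be the ball obtained by gluing $\Delta^{n+1}$, along its zeroth face, to the bottom of $\Pi^n$. Extend $q^*y$ to $L'$ by the constant simplex. The vectors $\mu-\lambda(a)$ and $u_0$ glue to a vector $u'$ on $L'$. It vanishes on the closure $K'$ of the complement of the top in $\partial L'$, and
$$(v,w)=\bar\lambda(a)+(u'|_{\rm top},0).$$

It remains to pass from $L'$ to $L$. Glue them along $\Delta^n$ to get a ball with boundary $K\cup K'$, and let $C$ be the cone over this ball. Then $\partial C=L\cup L'\cup L''$, where $L''$ is the cone over $K\cup K'$. Both $(C,L\cup L')$ and $(C,L'\cup L'')$ are standard pairs. Using the first, extend the given points of $S(L)$ and $S(L')$ to a point of $S(C)$. Using the second, extend the vector which is $u'$ on $L'$ and zero on $L''$. Its restriction $u$ to $L$ vanishes on $K$ and agrees with $u'$ on $\Delta^n$.

Every vector above is obtained from $(v,w)$ by a bounded linear map, so we have a splitting.
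\end{proof}

\begin{proposition}\label{prop:P}
Given a stage of height $n-1$, all the maps $P_n\to G^{\Lambda^n_j}$ are smooth and surjective. If a connected subset of $P_n$ lies over a tame set, then near it there is a holomorphic map to a Banach space whose derivative is split injective on the fibers of $V(P_n/H_n)$.
\end{proposition}

\begin{proof}
For $n=1$, the map $P_1\to S_1$ is \'etale, and the claims follow from Theorem \ref{thm:1} and Lemma \ref{lem:tame}. Let $n\geq2$, and argue by induction. Put $\Lambda=\Lambda^n_j$ and $R=G^\Lambda\times_{S(\Lambda)}S_n$, which is smooth and surjective over $G^\Lambda$. Taking the $j$-th face gives a map $R\to P_{n-1}$, and
$$P_n=R\times_{P_{n-1}}G_{n-1}.$$
Surjectivity follows from that of $\sigma_{n-1}$. Both $P_{n-1}$ and $G_{n-1}$ are smooth over $H_{n-1}$. Pulling them back along $G^\Lambda\to H_{n-1}$, we see that $P_n$ is a fiber product of smooth spaces over $G^\Lambda$. The sum of the vertical derivatives is
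\begin{equation}\label{eq:sum}
V(\Delta^n,\Lambda)\oplus V(G_{n-1}/H_{n-1})\to V(P_{n-1}/H_{n-1}).
\end{equation}
It is split surjective, by S2) and by Lemma \ref{lem:transverse} in degree $n-1$. This proves smoothness.

For the last claim, pair the map of Lemma \ref{lem:tame} with an embedding in $\C^N$ of the component of $G_{n-1}$ containing the zeroth faces. For $j=0$, the derivative of this pair is split injective on the source of \eqref{eq:sum}, in which $V(P_n/H_n)$ is complemented.
\end{proof}

\begin{proposition}\label{prop:homotopy}
Assume given a stage of height $n-1$. Let $G_n\to H_n$ be a smooth morphism of complex spaces, and $\sigma_n:G_n\to P_n$ a surjective map over $H_n$ satisfying S2). Then all the maps $G_n\to G^{\Lambda^n_j}$ are smooth and surjective. Moreover, every family $T\to P_n$ is locally homotopic, relative to its boundary, to a family that comes from $G_n$.
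\end{proposition}

\begin{proof}
Let $R$ be the space of pairs $(g,y)\in G_n\times S_{n+1}$ such that $y$ and $s_0\phi(g)$ agree on $\Lambda^{n+1}_0$. Such a $y$ is a homotopy from $\phi(g)$ to $d_0y$, relative to the boundary. The projection $R\to G_n$ is smooth, and has the section $g\mapsto(g,s_0\phi(g))$. Consider the map $R\to P_n$ over $H_n$ given by $(g,y)\mapsto(d_0y,\partial g)$. Along the section, its vertical derivative is the map of Lemma \ref{lem:transverse} for the pair $(\Delta^{n+1},\Lambda^{n+1}_0)$. So it is smooth there. As $\sigma_n$ is surjective, every family in $P_n$ lifts locally to $R$, which is the second claim.

By Proposition \ref{prop:P}, the map $R\to G^{\Lambda^n_j}$ is smooth along the section. Since $G_n$ is a retract of $R$ over $G^{\Lambda^n_j}$, it inherits the infinitesimal lifting property, and is smooth over $G^{\Lambda^n_j}$ by Remark \ref{rmk:facts}c). Surjectivity follows from that of $\sigma_n$ and from Proposition \ref{prop:P}.
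\end{proof}

\subsection{Constructing the groupoid}

We can now carry out the inductive step and deduce the main theorem.

\begin{proposition}\label{prop:step}
Every stage of height $n-1$ extends to a stage of height $n$.
\end{proposition}

\begin{proof}
Write $H=H_n$ and $P=P_n$. The space $H$ is Stein, being closed in a product of Stein spaces. Let $Y\to H$ be the total space of the pullback of $A_n$ along the last vertex of the horn, and regard $H$ as its zero section. The main part of $G_n$ will be an open subset of $Y$.

\smallskip
\emph{Step 1: the simplices that $G_n$ must contain.}
For $0\leq j<n$, the simplicial identities define maps $\hat s_j:G_{n-1}\to P$ lying over $s_j\phi$. Their projections $s_j:G_{n-1}\to H$ are closed embeddings, with left inverse $d_{j+1}$. Let $D_j$ be the image of $s_j$, and let $D=\bigcup_jD_j$. Note that $Y|_D=e^*A_n$. Similarly, $\iota$ and the faces of $I_n$ define a map $\hat\iota:I_n\to P$, and hence a map $I_n\to H$.

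Since $U$ is Stein, the projection $\A^n\to A_n^*$ has a linear section $\tau$. The weight $n$ ideal of $\OO_{I_n}$ is annihilated by the ideal of $U$. So $\tau\,\theta_1\cdots\theta_n$ is a well-defined section of $Y$ over $I_n$, and it vanishes on the degenerate simplices. The resulting map $I_n\to Y$ commutes with degeneracies and positive faces. It is a closed embedding: functions on $H$ give all weights less than $n$, their products give the decomposable elements of weight $n$, and $\tau$ gives the rest.

We claim that $\hat\iota$ and the $\hat s_j$ glue to a map $\sigma:I_n\cup D\to P$. We add the $D_j$ in increasing order. The retraction $\rho_j=s_jd_{j+1}:Y\to D_j$ maps $I_n$ into $s_jI_{n-1}$. For $i<j$ it maps $D_i$ into $s_js_iG_{n-2}=s_is_{j-1}G_{n-2}$. Therefore, as closed subspaces,
$$(I_n\cup D_0\cup\dots\cup D_{j-1})\cap D_j=s_jI_{n-1}\cup\bigcup_{i<j}s_js_iG_{n-2}.$$
On each subspace on the right, the map already defined agrees with $\hat s_j$, by the simplicial identities. The claim follows from Remark \ref{rmk:facts}b).

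In the same way, after adding the degenerate $n$-simplices to $\Gamma$, the labels glue to a locally constant function on $D$. By S3), $\sigma$ maps each component of $D$ into the tame set prescribed by its label.

\smallskip
\emph{Step 2: the normal derivative.}
By Remark \ref{rmk:transport}, there is a transport $\lambda$ along $\sigma|_D$ which equals $\pr^*\iota_n$ over $U$. Let $D^{(1)}$ be the first-order neighborhood of the zero section in $Y|_D$. Then $\sigma|_D$ and $\bar\lambda$ define a map $D^{(1)}\to P$ over $H$. We claim that it glues with $\sigma$ on
$$T_0=I_n\cup D^{(1)}.$$
The claim is local, and we only need to check it near $U$. Write $P=H\times\E$ locally, and extend $\sigma$ to a local map $\tilde\sigma:Y\to\E$. Let $\beta:Y|_D\to\E$ be the linear map given by $\bar\lambda$ minus the derivative of $\tilde\sigma$ along the fibers of $Y$. The subspace $I_n$ contains the first-order neighborhood of the zero section in $Y|_U$, and by S2) the derivative of $\hat\iota$ there is $\bar\lambda$. So $\beta$ vanishes on $U$.

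Extend $\beta$ locally to a fiberwise linear map on $Y$. It vanishes on $I_n$, because its coefficients lie in the ideal of $U$ and the fiber coordinates have weight $n$. Thus $\tilde\sigma+\beta$ restricts to the given maps on both $I_n$ and $D^{(1)}$, which proves the claim.

\smallskip
\emph{Step 3: thickening.}
The space $T_0$ has the same points as $D$. By Proposition \ref{prop:P} and Lemma \ref{lem:extension}, the map on $T_0$ extends to a map $\sigma:G'\to P$ over $H$, where $G'$ is a neighborhood of $D$ in $Y$. By Siu's theorem \cite{Siu}, $D$ has a basis of Stein neighborhoods, so we can keep $G'$ Stein whenever we shrink it. Shrink it so that the labels extend and S3) holds.

Extend $\lambda$ to a transport $\lambda'$ along $\sigma$. The bundle map
$$V(G'/H)\oplus V(\Pi^n,K^n)\to\sigma^*V(P/H),\qquad(u,\mu)\mapsto\sigma_*u-(\mu|_{\rm top},0),$$
is split surjective at the points of $D$, by Step 2 and Lemma \ref{lem:transverse}. This is an open condition, so after shrinking it holds on $G'$. Over $D$, the pair $(\id,0)$ lifts $\bar\lambda'$ through this map. By Remark \ref{rmk:B}, it extends to a lift $(\varepsilon_n,\mu)$ over $G'$. Then $\lambda_n=\lambda'+\mu$ is a transport, and $\sigma_*\varepsilon_n=\bar\lambda_n$. After one more shrinking, $\varepsilon_n$ is an isomorphism. So S2) holds on $G'$.

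\smallskip
\emph{Step 4: the other components.}
Let $z$ be any point of $P$, lying over $p\in H$, and choose a transport $\lambda$ at $z$. As $P\to H$ is smooth, there is a map $\sigma$ over $H$, from a neighborhood $G^z$ of $(p,0)$ in $H\times A_{n,e(z)}$ to $P$, with value $z$ and vertical derivative $\bar\lambda$ at $(p,0)$. The second paragraph of Step 3 applies with this point in place of $D$. So we can take $G^z$ Stein, satisfying S2), and lying over a tame set. We give it a new non-degenerate label.

Finally, put $G_n=G'\sqcup\bigsqcup_{z\in P}G^z$. The faces and $\phi$ are defined by $\sigma:G_n\to P$. The degeneracies and the embedding of $I_n$ are those of Step 1. The simplicial identities hold because $\sigma s_j=\hat s_j$, and the factorization of $\iota$ holds because $\sigma|_{I_n}=\hat\iota$. The map $\sigma$ is surjective, and S1) follows from Proposition \ref{prop:homotopy}.
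\end{proof}

A simplicial Banach analytic space defines a simplicial sheaf on complex spaces. A map is a {\bf stalkwise weak equivalence} if it induces a weak equivalence on the simplicial sets of maps from every germ of a complex space.

\begin{theorem}[Integration]\label{thm:3}
Let $A$ be a higher Lie algebroid over a complex space $X$, and let $U$ be the disjoint union of a cover of $X$ by Stein open sets. There is a higher Lie groupoid $G$ such that:
\begin{enumerate}[a)]
\item $G_0=U$, and $G_n$ is a Stein space, smooth over $U$ of relative dimension $\sum_{k=1}^n\binom nk r_k$;
\item $G$ integrates $A|_U$;
\item there is a stalkwise weak equivalence $\phi:G\to S$.
\end{enumerate}
If $X$ is Stein, one can take $U=X$.
\end{theorem}

\begin{proof}
Iterate Proposition \ref{prop:step}. No step alters the previous degrees, so we obtain a higher Lie groupoid $G$ and maps $I\to G\to S$. By S2), $G_k\to H_k$ has relative dimension $r_k$. The simplex $\Delta^n$ is obtained from its zeroth vertex by filling one zeroth horn for each face of positive dimension containing that vertex, and this gives a). Theorem \ref{thm:2} gives b).

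The stalks of $G$ and $S$ are Kan complexes, since smooth surjections have local sections. The map $\phi$ is surjective on the vertices of the stalks. By Proposition \ref{prop:homotopy}, a simplex in a stalk of $S$, with boundary lifted to $G$, lifts to $G$ up to a homotopy relative to its boundary. This is the usual criterion for a weak equivalence of Kan complexes, so c) holds.
\end{proof}

\section{Refinements and applications}

In this last section $X=U$ is Stein, except in Corollary \ref{cor:real}, and $G$ is the groupoid of Theorem \ref{thm:3}.

\subsection{Size, truncation and cocycles}

The groupoid $G$ has uncountably many components. If one only asks for an integration, and not for the equivalence with $S$, it can be made smaller.

\begin{proposition}\label{prop:countable}
If $X$ is second countable, then $A$ is integrated by a higher Lie groupoid made of second countable Stein spaces.
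\end{proposition}

\begin{proof}
Start with the components of the $G_n$ that meet $X$. Suppose given a countable set of components closed under faces and degeneracies. Its horn spaces are second countable and the horn maps of $G$ are open, so countably many further components fill all its horns. Add these, close again under faces and degeneracies, and repeat. The union is a higher Lie groupoid, open and closed in $G$, with the same germ along $X$.
\end{proof}

\begin{proposition}
Every Lie $m$-algebroid over a Stein space is integrated by a Hausdorff Lie $(m+2)$-groupoid.
\end{proposition}

\begin{proof}
The maps $G_k\to H_k$ are \'etale for $k>m$. For $n\geq m+2$, let $K$ be the $(m+1)$-skeleton of $\Delta^n$, and $K_0$ the union of the $(m+1)$-faces containing the vertex $0$. The map $G_n\to G^{K_0}$ is \'etale, since $\Delta^n$ is obtained from $K_0$ by filling zeroth horns of dimension at least $m+2$. The map $G^K\to G^{K_0}$ is locally a closed embedding, since the same holds for $G_{m+1}\to G^{\partial\Delta^{m+1}}$. Hence $G_n\to G^K$ is \'etale.

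So the image $\bar G$ of $G$ in its $(m+1)$-coskeleton is open, and $G\to\bar G$ is \'etale and surjective in each degree. It follows that $\bar G$ has smooth horn maps, and the same differentiation as $G$. Its underlying simplicial set is a Moore--Postnikov truncation of a Kan complex, hence Kan \cite[\S8]{May}. For $n>m+2$ each horn contains $K$, so the horn maps are bijective, and therefore isomorphisms.
\end{proof}

As in \cite{CdH}, the quotient defining the differentiation gives a {\bf van Est map}, from normalized holomorphic cochains on $G$ to $\A(X)$. In our case it is restriction to $I$.

\begin{proposition}\label{prop:cocycles}
The van Est map of $G$ has a right inverse which is a map of complexes. In particular, every cocycle of $A$ is the differentiation of a holomorphic cocycle on $G$.
\end{proposition}

\begin{proof}
Send $c\in\A^n(X)$ to the holomorphic function $g\mapsto\int_{\Delta^n}\phi(g)^*c$. This vanishes on degenerate simplices, and gives a map of complexes by Stokes' theorem. By \eqref{eq:integral}, its composite with the van Est map is $\pm\id$ in each degree, hence an automorphism of the complex $\A(X)$.
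\end{proof}

\subsection{Singular and real-analytic examples}

We close with the examples mentioned in the introduction. The first uses the theorem of Laurent-Gengoux and Louis \cite{LL}: every free resolution of a Lie--Rinehart algebra, over a commutative algebra in characteristic zero, carries a higher Lie algebroid structure inducing the given bracket and anchor.

\begin{corollary}\label{cor:LR}
Let $R$ be a finitely generated $\C$-algebra, and $\mathfrak l$ a Lie--Rinehart algebra that is finitely generated as an $R$-module. There is a higher Lie groupoid over $X=(\operatorname{Spec}R)^{an}$, made of Stein spaces, whose higher Lie algebroid is a resolution of $\mathfrak l^{an}$ inducing its bracket and anchor.
\end{corollary}

\begin{proof}
As $R$ is Noetherian, $\mathfrak l$ has a resolution by free modules of finite rank. Endow it with the structure given by \cite{LL}. Analytification is exact and $X$ is Stein, so Theorem \ref{thm:3} applies.
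\end{proof}

This covers every algebraic singular foliation on an affine scheme, including the module of all derivations of $R$. For Poisson structures there is a finer infinitesimal object. Herbig, Herden and Seaton \cite{HHS} show that, if $R$ is the quotient of a polynomial Poisson algebra by a Poisson ideal, then the cotangent complex of $R$ is a higher Lie algebroid of finite rank in each degree, lifting the Koszul bracket. Theorem \ref{thm:3} then gives the following.

\begin{corollary}\label{cor:poisson}
Let $X\subset\C^N$ be the subspace defined by a polynomial Poisson ideal for a polynomial Poisson bracket. The cotangent complex of $X$, with its higher Koszul brackets, is integrated by a higher Lie groupoid over $X$ made of Stein spaces.
\end{corollary}

\begin{example}
Let $X=\{f=0\}\subset\C^3$, with the Jacobian bracket of a non-constant polynomial $f$. The Kleinian singularities are of this form. The cotangent complex is the Lie 2-algebroid $df:\OO_X\to\OO_X^3$. Its integration has $G_1$ and $G_2$ smooth over $X$, of relative dimensions $3$ and $7$, at the singular points as well as the regular ones.
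\end{example}

The proof of Theorem \ref{thm:3} also works over the real numbers, where the Stein condition disappears.

\begin{corollary}\label{cor:real}
Every real-analytic higher Lie algebroid over a second countable real-analytic manifold $M$ is integrated by a higher Lie groupoid with $G_0=M$, made of finite-dimensional, Hausdorff, second countable real-analytic manifolds.
\end{corollary}

\begin{proof}
Use real-valued flat forms and real-analytic maps throughout. The local arguments are unchanged, and the spectral projection in Lemma \ref{lem:extension} is real because its contour is symmetric under conjugation. The Stein condition was used only to obtain embeddings, finite sets of generating sections, and Theorem B.

Now all the $G_n$ and $H_n$ are manifolds, and Theorem B is applied only to closed subspaces of manifolds defined by coherent ideals. A real-analytic manifold has a complexification in which it has a basis of Stein neighborhoods, and each of its components embeds in some $\R^N$ \cite{Grauert}. By paracompactness, coherent ideals, Banach bundles and their sections extend to some such neighborhood. Only finitely many of these objects occur in each application. So Theorem B, and the existence of generating sections, follow from the complex case by taking real parts. Finally, apply the argument of Proposition \ref{prop:countable}.
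\end{proof}

\end{document}
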